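\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Cone angles larger than $2\pi$]{K\"ahler--Einstein metrics on surfaces with cone angle larger than $2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the K\"ahler metrics given by a complex Monge--Amp\`ere equation whose right hand side vanishes along a smooth curve $D$ in a compact K\"ahler surface. We prove that there is an absolute constant $\beta_0>1$ such that, for $1<\beta\leq\beta_0$, the metric has a cone singularity of angle $2\pi\beta$ at every point of $D$. This gives K\"ahler--Einstein metrics with cone angle larger than $2\pi$, in a range of angles that depends neither on the surface nor on the curve. We also show that the statement is false for every $\beta>3/2$.
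\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega_0)$ be a compact K\"ahler surface and let $D\subset X$ be a smooth curve, cut out by a section $s$ of a Hermitian line bundle. This paper is about the behaviour along $D$ of $\omega=\omega_0+dd^c\varphi$, where $\varphi$ is a bounded $\omega_0$-plurisubharmonic solution of
\begin{equation}\label{eqn:main}
	(\omega_0+dd^c\varphi)^2=\abs{s}^{2\beta-2}e^{F+\mu\varphi}\omega_0^2 .
\end{equation}
Here $\beta>0$, $\mu\in\mathbb R$ and $F\in C^\infty(X)$. For suitable data this is the K\"ahler--Einstein equation on $X\setminus D$. Near a point of $D$ one expects $\omega$ to resemble the space $X_\beta$, that is, $\C^2$ with the metric
\begin{equation*}
	g_\beta=\abs{z}^{2\beta-2}\abs{dz}^2+\abs{d\xi}^2 .
\end{equation*}

For $\beta<1$ this expectation is correct in all dimensions. The problem was raised by Tian \cite{Ti} and Donaldson \cite{Do} and was solved in \cite{Br,CGP,JMR,GP}. See \cite{CW,YZ} for finer regularity.

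The equation with $\beta>1$ goes back to Yau \cite{Ya}. He solved it for $\mu\geq0$ and proved that $\omega$ is smooth away from $D$ and bounded above by a multiple of $\omega_0$. This does not tell us in which directions $\omega$ degenerates along $D$. On a Riemann surface the question does not arise, and all angles can be treated \cite{Tr}. In higher dimensions Gui and Yin \cite{GY} extended the linear Schauder theory on $X_\beta$ to all $\beta>0$. For the nonlinear equation we know of no published result showing that Yau's solution has a cone singularity along a general smooth divisor, even when $\beta$ is close to $1$.

There are two new difficulties when $\beta>1$. First, $\re(z\bar\xi)$ is a harmonic function on $X_\beta$ of degree $1+1/\beta<2$ whose complex Hessian is unbounded. Geometrically, a cone metric has a kernel along $D$, which is a line field transverse to $D$. This line field has to be found together with the solution. It is not holomorphic in general, since a holomorphic one would split the normal sequence of $D$. (For the role of this splitting when $\beta<1$, see \cite{dB}.) Second, the Ricci curvature contains the negative measure $-2\pi(\beta-1)[D]$, so that both the Schwarz lemma and the Bishop--Gromov inequality are lost.

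The difficulties are not only technical. The map $(z,\xi)\mapsto(z^3/3-z\xi,\xi)$ has Jacobian $z^2-\xi$. The pull-back of the flat metric is therefore a local solution with $\beta=2$ along a smooth curve, and its kernel is tangent to the curve at the origin.

Our main result says that nothing of this kind happens in a universal range of angles.

\begin{thm}\label{thm:main1}
	There is an absolute constant $\beta_0>1$ with the following property. Let $1<\beta\leq\beta_0$ and let $\varphi$ be a bounded $\omega_0$-plurisubharmonic solution of \eqref{eqn:main}. Let $(z,\xi)$ be holomorphic coordinates centered at any point $p\in D$, with $D=\set{z=0}$. Then near $p$ the metric of $\omega$ is
	\begin{equation}\label{eqn:cone}
		g=W\abs{d\xi+V\,dz}^2+\frac{e^{h}}{W}\abs{z}^{2\beta-2}\abs{dz}^2,
	\end{equation}
	where $W$, $V$, $h$ are of class $C^{1/4}$ in a full neighborhood of $p$ and $W(p)>0$. Moreover, there are $C^1$ coordinates $(z,w)$ near $p$, with $w=\xi$ on $D$, in which
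	\begin{equation*}
		g=\bigl(1+O(\abs{z}^{1/8})\bigr)\Bigl(W\abs{dw}^2+\frac{e^{h}}{W}\abs{z}^{2\beta-2}\abs{dz}^2\Bigr).
	\end{equation*}
\end{thm}

Together with Yau's existence theorem, this gives the following.

\begin{cor}
	Let $1<\beta\leq\beta_0$. If $K_X-(\beta-1)D$ is ample, then $X$ has a K\"ahler--Einstein metric of negative curvature with cone angle $2\pi\beta$ along $D$, in the sense of Theorem \ref{thm:main1}. If $K_X-(\beta-1)D$ is numerically trivial, then every K\"ahler class contains a Ricci-flat metric of this kind.
\end{cor}

Our second result shows that a restriction on $\beta$ is necessary.

\begin{thm}\label{thm:main2}
	For every $\beta>3/2$ there are a smooth projective surface $X$, a smooth curve $D$ with $K_X-(\beta-1)D$ ample, and a point $p\in D$, at which the conclusion of Theorem \ref{thm:main1} fails for the K\"ahler--Einstein metric. In suitable holomorphic charts centered at $p$, rescalings of this metric converge, away from the axis, to $g_{2\beta-1}$.
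\end{thm}

Thus the best value of $\beta_0$ lies in $(1,3/2]$. We do not determine it, and our $\beta_0$ is not explicit. Theorem \ref{thm:main1} is also proved only for surfaces, for a reason explained in Remark \ref{rem:dim}.

Since $\beta_0$ does not depend on the data, Theorem \ref{thm:main1} cannot be obtained by perturbing the smooth solution at $\beta=1$. The proof has three parts. First we show that a solution which is close to the model at one scale satisfies \eqref{eqn:cone} at smaller scales. This is an iteration in which the troublesome harmonic functions are absorbed by changes of coordinates. It follows the small perturbation method of Savin \cite{Sa} and its use for singular K\"ahler metrics by Chiu and Sz\'ekelyhidi \cite{CS}. See \cite{CX} for a related construction, and \cite{LeS} for a real analogue of our equation.

Next, assuming that there is no uniform scale to start from, we choose a point where the starting scale is tiny and the tangential coefficient $W$ is almost maximal. This is possible because $W\geq c\abs{z}^{2\beta-2}$, so that $W$ can decay only slowly.

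Finally, we apply one step of the Ricci iteration \cite{Ru} at that scale. It produces a nearby metric with almost nonnegative Ricci curvature. The maximality of $W$ forces this metric to be almost Euclidean on a much larger ball. A theorem of Liu and Sz\'ekelyhidi \cite{LS} then provides a larger starting scale, which is a contradiction.

Section \ref{sec:pre} fixes notation and lists the results we quote. Section \ref{sec:box} contains the iteration. In Section \ref{sec:scale} we reduce Theorem \ref{thm:main1} to an a priori estimate, which is proved in Sections \ref{sec:ricci} and \ref{sec:proof}. Theorem \ref{thm:main2} is proved in Section \ref{sec:example}. The proof of one lemma is postponed to the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
\begin{enumerate}[(i)]
	\item $dd^c=\sqrt{-1}\partial\bar\partial$. The metric of $dd^cu$ is $\sum u_{i\bar j}dx_id\bar x_j$, its Laplacian is $\triangle=u^{i\bar j}\partial_i\partial_{\bar j}$, and $\det u$ means $\det(u_{i\bar j})$.
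	\item $Q_r=\set{\abs{\zeta}<r,\ \abs{w}<r}\subset\C^2$, and the \emph{axis} is $\set{\zeta=0}$. $\B_r$ is the Euclidean ball of radius $r$ in the coordinates $(z,\xi)$.
	\item $\gamma=\beta-1$. Until Section \ref{sec:example} we assume $0<\gamma\leq1/100$.
	\item $C$ and $c$ are absolute positive constants, and $A\approx B$ means $cB\leq A\leq CB$. The constant $\Lambda$ may depend on all the data of \eqref{eqn:main}, on $\varphi$ and on the coordinates, but never on the parameter $\delta$ introduced below.
\end{enumerate}

\subsection{Basics on the Monge--Amp\`ere equation}\label{subsec:MA}
Suppose that a bounded $\omega_0$-plurisubharmonic function solves $\omega^2=e^{\psi_+-\psi_-}\omega_0^2$, where $\psi_\pm$ are quasi-plurisubharmonic and $\psi_-$ is bounded. Then $\omega$ is bounded above by a multiple of $\omega_0$. The multiple depends only on $\omega_0$, $\sup\psi_+$, $\sup\abs{\psi_-}$ and lower bounds for $dd^c\psi_\pm$ (\cite{Ya,Pa}, \cite[Appendix B]{BBEGZ}). Hence in \eqref{eqn:main} the function $F+\mu\varphi$ has bounded complex Hessian, and therefore bounded gradient.

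Fix $p\in D$ and coordinates $(z,\xi)$ as in Theorem \ref{thm:main1}, dilated so that they are defined near $\overline{\B}_2$. After changing the Hermitian metric and $F$, we may assume $\abs{s}=\abs{z}$ on $\B_2$. For $0<\delta\leq1$ choose smooth functions $F_\delta$ with $\abs{F_\delta}+\abs{dF_\delta}+\abs{dd^cF_\delta}\leq\Lambda$, converging uniformly to $F+\mu\varphi$ as $\delta\to0$, and normalized so that
\begin{equation*}
	(\omega_0+dd^c\varphi_\delta)^2=(\abs{s}^2+\delta^2)^\gamma e^{F_\delta}\omega_0^2
\end{equation*}
has a smooth solution with $\sup\varphi_\delta=0$ \cite{Ya}. The $\varphi_\delta$ are uniformly bounded and converge to $\varphi$ up to a constant \cite{Ko}.

{\bf In Sections \ref{sec:box}--\ref{sec:proof}, $\omega$ and $g$ denote the smooth metric $\omega_0+dd^c\varphi_\delta$.} On $\B_2$ we write $\omega=dd^cu$ and $f(z)=(\abs{z}^2+\delta^2)^\gamma$. Then
\begin{equation}\label{eqn:local}
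	\det u=fe^h,\qquad \Lambda^{-1}fI\leq(u_{i\bar j})\leq\Lambda I,\qquad \abs{h}+\abs{dh}+\abs{dd^ch}\leq\Lambda .
\end{equation}
With $W=u_{\xi\bar\xi}$ and $V=u_{z\bar\xi}/W$ we have the identities
\begin{equation}\label{eqn:WV}
	g=W\abs{d\xi+Vdz}^2+\frac{\det u}{W}\abs{dz}^2,\qquad \abs{\nabla z}^2=u^{z\bar z}=\frac{W}{\det u}.
\end{equation}
For any smooth strictly plurisubharmonic $u$, the computation of Aubin and Yau gives
\begin{equation}\label{eqn:AY}
	\triangle\log W\geq\frac{(\log\det u)_{\xi\bar\xi}}{W}.
\end{equation}
Since $f$ does not depend on $\xi$, it does not contribute to the right hand side.

We use three more facts.
\begin{enumerate}[(M1)]
	\item Let $U,U'$ be continuous and plurisubharmonic on the closure of a domain in $Q_1$. If $U\leq U'$ on the boundary and $\det U\geq\det U'-e$ for a constant $e\geq0$, then $U\leq U'+2\sqrt e$. This is the comparison principle \cite{BT} applied to $U+\sqrt e(\abs{\zeta}^2+\abs{w}^2-2)$.
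	\item Let $P$ be smooth and strictly plurisubharmonic on a closed ball, and let $U$ be $C^2$ and plurisubharmonic there. If $\epsilon=\norm{U-P}_{C^0}+\norm{\det U-\det P}_{C^1}$ is small, then $\norm{U-P}_{C^{2,1/2}}\leq K\epsilon$ on the ball of half the radius. The smallness and $K$ depend only on the radius, the $C^4$ norm of $P$ and a lower bound for $dd^cP$. This is Savin's theorem \cite{Sa}, in the form of \cite[Corollary 1.4]{CX} or \cite[Theorem 1.2]{LZ}, followed by the Schauder estimate for the linear equation satisfied by $U-P$.
	\item Let $b\geq1$, $q>0$, and let $\phi$ be a bounded harmonic function near the origin of $X_b$. Then $\phi$ is continuous and equals a harmonic $X_b$-polynomial of degree less than $q$ plus $O(d^q)$, where $d$ is the distance to the origin. The coefficients and the remainder are controlled by $\sup\abs{\phi}$ \cite[Section 5]{GY}. In coordinates $(\zeta,w)$, an $X_b$-polynomial is a combination of the functions $\abs{\zeta}^{2bj}\zeta^kw^l\bar w^m$, of degree $2j+k/b+l+m$, and their conjugates.
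\end{enumerate}

\subsection{Basics on lower Ricci bounds}
Consider a compact Riemannian four-manifold with Ricci curvature bounded below by an absolute constant. Let $B_R$ be the ball of radius $R$ about a point $o$, and let $\avg$ denote the mean value. The following statements are standard \cite{LY,SC,Ch}.
\begin{enumerate}[(R1)]
	\item If $\phi\geq0$ and $\triangle\phi\geq-\epsilon$ on $B_{2R}$, then $\sup_{B_R}\phi\leq C(R)(\avg_{B_{2R}}\phi+\epsilon)$.
	\item If $\phi\geq0$ and $\triangle\phi\leq\epsilon$ on $B_{2R}$, then $\avg_{B_R}\phi\leq C(R)(\phi(o)+\epsilon)$.
	\item If $\Xi-\triangle\Xi=\phi\geq0$ on the whole manifold, then $\avg_{B_R}\phi\leq C(R)\Xi(o)$. This follows from the Li--Yau lower bound for the heat kernel.
	\item A harmonic function $\phi$ on $B_{2R}$ satisfies $\sup_{B_R}\abs{\nabla\phi}\leq C(R)\sup_{B_{2R}}\abs{\phi}$.
\end{enumerate}
Now take a pointed sequence of compact K\"ahler surfaces with $\Ric\geq-o(1)$, converging in the Gromov--Hausdorff sense to a space $Z$.
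\begin{enumerate}[(R1)]
	\setcounter{enumi}{4}
	\item Let $\zeta$ be holomorphic functions, bounded at the base points, such that on each fixed ball $\abs{\nabla\zeta}$ is bounded and $\avg\bigl(\bigl|\abs{\nabla\zeta}^2-1\bigr|+\abs{\nabla^2\zeta}^2\bigr)\to0$. Then, along a subsequence, $Z=\C\times Y$ and $\zeta$ converges to the projection \cite{CC1,Ch}.
	\item If the sequence is not collapsed, the volume measures converge to $\mathcal H^4$. If in addition $Z$ has asymptotic volume ratio $1$, then $Z=\mathbb R^4$ \cite{Co,CC2}.
	\item If $Z=\mathbb R^4$, there are holomorphic charts on balls of radii tending to infinity which are $o(1)$-Gromov--Hausdorff approximations on each fixed ball. In these charts the metrics have potentials that converge locally uniformly to the Euclidean one \cite[Theorem 1.4]{LS}.
\end{enumerate}

\section{Boxes and the H\"older estimate}\label{sec:box}

In this section we show that closeness to the model at one scale implies a H\"older estimate for $W$ and $V$, uniformly in $\delta$.

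\subsection{Linearization}
The following lemma is proved in the appendix. Here we need it for $b=1$. The case $b>2$ is used in Section \ref{sec:example}.

\begin{lem}\label{lem:linear}
	Let $b\geq1$ and $r\leq1$. Let $f_j(\zeta)$ be continuous radial functions with $0\leq f_j\leq1$, converging smoothly to $\abs{\zeta}^{2b-2}$ on compact subsets of the punctured unit disc. Let $\psi_j$ be the radial solution of $(\psi_j)_{\zeta\bar\zeta}=f_j$ with $\psi_j(0)=0$, and set $P_j=\abs{w}^2+\psi_j$. Let $U_j$ be continuous plurisubharmonic functions on $Q_r$ with
	\begin{equation*}
		\abs{U_j-P_j}\leq\epsilon_j\to0,\qquad \det U_j=f_j+e_j,\qquad \sup\abs{e_j}=o(\epsilon_j^2).
	\end{equation*}
	Assume that on each compact set disjoint from the axis, $U_j$ is $C^2$ for large $j$ and $\norm{e_j}_{C^1}=o(\epsilon_j)$. Then a subsequence of $(U_j-P_j)/\epsilon_j$ converges locally uniformly in $Q_r$ to a harmonic function on $X_b$.
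\end{lem}

\subsection{The definition}
The charts we use preserve the function $z$ up to scale and are affine along its level sets.

\begin{defn}
	A {\bf box} of height $t>0$ and width $a_\Phi>0$ is a map $\Phi:Q_1\to\B_2$ of the form
	\begin{equation*}
		\Phi(\zeta,w)=(t\zeta,\ \ell(\zeta)+a_\Phi w),
	\end{equation*}
	with $\ell$ holomorphic. We set
	\begin{equation*}
		\lambda_\Phi=ta_\Phi\sqrt{f(t)e^{h(\Phi(0))}},\qquad U_\Phi=\lambda_\Phi^{-1}u\circ\Phi,\qquad h_\Phi=h\circ\Phi-h(\Phi(0)).
	\end{equation*}
	Let $f_t(\zeta)=f(t\zeta)/f(t)$, let $\psi_t$ be the radial solution of $(\psi_t)_{\zeta\bar\zeta}=f_t$ with $\psi_t(0)=0$, and put
	\begin{equation*}
		E(\Phi)=\inf_H\sup_{Q_1}\bigl|U_\Phi-\abs{w}^2-\psi_t-H\bigr|,
	\end{equation*}
	where $H$ runs over pluriharmonic functions.
\end{defn}

The normalization is chosen so that $\det U_\Phi=f_te^{h_\Phi}$. Note that $\abs{\zeta}^{2\gamma}\leq f_t\leq1$, and hence $\bigl|\psi_t-\abs{\zeta}^2\bigr|\leq C\gamma$. The formula for $\Phi$ makes sense for all $w\in\C$, and we use this extension without comment. We write $W_\Phi,V_\Phi$ for the coefficients in \eqref{eqn:WV} computed from $U_\Phi$ in the coordinates $(\zeta,w)$.

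\begin{lem}\label{lem:size}
	If $E(\Phi)<1/100$, then $\Lambda^{-1}t^{1+\gamma}\leq a_\Phi\leq\Lambda t^{1-\gamma}$, and $\abs{\ell'}\leq\Lambda t^{1-\gamma}$ for $\abs{\zeta}\leq0.9$.
\end{lem}

\begin{proof}
	Since $U_\Phi-H$ is bounded, $dd^cU_\Phi$ has mass at most $C$ on $Q_{0.95}$. The lower bound in \eqref{eqn:local} gives
	\begin{equation*}
		\int_{Q_{0.95}}\abs{\zeta}^{2\gamma}\bigl(a_\Phi^2+\abs{\ell'}^2\bigr)\leq\Lambda\lambda_\Phi/f(t)\leq\Lambda a_\Phi t^{1-\gamma}.
	\end{equation*}
	This bounds $a_\Phi$, and then the holomorphic function $\ell'$. By Jensen's formula in the variable $w$, the function $W_\Phi=a_\Phi^2W/\lambda_\Phi$ is at least $1/2$ somewhere. Hence $\lambda_\Phi\leq\Lambda a_\Phi^2$, which is the lower bound.
\end{proof}

Therefore there is $t_1>0$, independent of $\delta$, such that
\begin{equation}\label{eqn:hsmall}
	\norm{h_\Phi}_{C^1(Q_{0.9})}\leq t^{3/4}\qquad\text{if } E(\Phi)<1/100 \text{ and } t\leq t_1 .
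\end{equation}
For $\epsilon\leq1/100$, we call $\Phi$ {\bf $\epsilon$-good} if $E(\Phi)<\epsilon$ and $t\leq\min\set{t_1,\epsilon^3}$.

\subsection{The iteration}

\begin{lem}\label{lem:improve}
	There are absolute constants $\theta,\epsilon_1\in(0,1/100)$ such that the following holds for $\gamma,\epsilon\leq\epsilon_1$. If $\Phi$ is $\epsilon$-good and $\abs{w_0}\leq3/4$, then there are $c_1\in\C$ and $m>0$, with $\abs{c_1}+\abs{m-1}\leq C\epsilon$, such that the box
	\begin{equation*}
		\Phi'(\zeta,w)=\Phi(\theta\zeta,\ w_0+c_1\theta\zeta+m\theta\kappa w),\qquad \kappa=\sqrt{f(\theta t)/f(t)}\in[\theta^\gamma,1],
	\end{equation*}
	is $\theta^{1/3}\epsilon$-good.
\end{lem}

\begin{proof}
	Fix $\theta$, to be chosen below, and suppose that the lemma fails along a sequence with $\gamma,\epsilon\to0$. We may assume that $w_0$ converges. Since $t^{3/4}\leq\epsilon^{9/4}$, \eqref{eqn:hsmall} allows us to apply Lemma \ref{lem:linear} with $b=1$ on $Q_{0.9}$. So, modulo pluriharmonic functions,
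	\begin{equation*}
		U_\Phi=\abs{w}^2+\psi_t+\epsilon\phi+o(\epsilon),
	\end{equation*}
	where $\phi$ is harmonic for the Euclidean metric and $\abs{\phi}\leq1$. The second order Taylor polynomial of $\phi$ at $(0,w_0)$ is a pluriharmonic function plus
	\begin{equation*}
		A_1\bigl(\abs{w-w_0}^2-\abs{\zeta}^2\bigr)+2\re\bigl(A_2\zeta\,\overline{(w-w_0)}\bigr),\qquad \abs{A_1}+\abs{A_2}\leq C.
	\end{equation*}
	Put $m=(1+\epsilon A_1)^{-1}$ and $c_1=-\epsilon A_2$. Since $\psi_t\to\abs{\zeta}^2$, on $(0,w_0)+Q_{2\theta}$ we get, again modulo pluriharmonic functions,
	\begin{equation*}
		U_\Phi=m^{-1}\abs{w-w_0-c_1\zeta}^2+m\psi_t+O(\theta^3\epsilon)+o(\epsilon).
	\end{equation*}
	Now $\psi_t(\theta\zeta)=\theta^2\kappa^2\psi_{\theta t}(\zeta)$, and $\lambda_{\Phi'}/\lambda_\Phi=m\theta^2\kappa^2(1+o(\epsilon))$ by \eqref{eqn:hsmall}. Hence $E(\Phi')\leq C\theta\epsilon+o(\epsilon)$. The height of $\Phi'$ is $\theta t\leq(\theta^{1/3}\epsilon)^3$. This is a contradiction if $C\theta<\theta^{1/3}$.
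\end{proof}

From now on $\gamma\leq\epsilon_1$.

\begin{prop}\label{prop:holder}
	If $\epsilon$ is smaller than an absolute constant and $\Phi$ is $\epsilon$-good, then
	\begin{equation*}
		\norm{W_\Phi-1}_{C^{1/4}(Q_{2/3})}+\norm{V_\Phi}_{C^{1/4}(Q_{2/3})}\leq C\epsilon .
	\end{equation*}
\end{prop}

\begin{proof}
	By continuity it is enough to consider points off the axis. Let $y\in\Phi(Q_{3/4})$ be such a point. We define boxes $\Phi_k$ starting from $\Phi_0=\Phi$. Write $y=\Phi_k(\zeta_k,w_k)$. If $\abs{\zeta_k}>\theta/2$, we stop. Otherwise we apply Lemma \ref{lem:improve} to $\Phi_k$ with $w_0=w_k$, and get $\Phi_{k+1}$ with $\abs{\zeta_{k+1}}\leq1/2$ and $\abs{w_{k+1}}\leq C\epsilon$. The box $\Phi_k$ is $\theta^{k/3}\epsilon$-good, and the process stops after finitely many steps.

	Composing the changes of coordinates and summing a geometric series, we find
	\begin{equation*}
		\Phi_k(\zeta,w)=\Phi(\theta^k\zeta,\ w_k'+c_k\theta^k\zeta+m_k\theta^k\kappa_kw),
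	\end{equation*}
	with $\abs{c_k}+\abs{m_k-1}\leq C\epsilon$ and $\theta^{k\gamma}\leq\kappa_k\leq1$. At corresponding points,
	\begin{equation}\label{eqn:transform}
		W_\Phi=m_k^{-1}e^{h_\Phi(0,w_k')/2}\,W_{\Phi_k},\qquad V_\Phi=-c_k+m_k\kappa_kV_{\Phi_k}.
	\end{equation}
	In the last box, (M2) applies on the ball of radius $\theta/4$ about $(\zeta_k,w_k)$. On the ball of radius $\theta/8$ it gives
	\begin{equation}\label{eqn:last}
		\norm{W_{\Phi_k}-1}_{C^{1/2}}+\norm{V_{\Phi_k}}_{C^{1/2}}\leq C\theta^{k/3}\epsilon .
	\end{equation}
	With \eqref{eqn:transform}, this proves $\abs{W_\Phi-1}+\abs{V_\Phi}\leq C\epsilon$ on $Q_{3/4}$. The same bound then holds for each $\Phi_k$, with $\theta^{k/3}\epsilon$ in place of $\epsilon$.

	Now let $y,y'\in\Phi(Q_{2/3})$ have distance $d$ in the coordinates of $\Phi$. In the coordinates of the box $\Phi_k$ attached to $y$, their distance is $d_k\leq C\theta^{-k(1+\gamma)}d$. Suppose that $d_k<\theta/8$ until the process stops. Then \eqref{eqn:transform} and \eqref{eqn:last} bound the difference of the values of $(W_\Phi,V_\Phi)$ by $C\epsilon\theta^{k/3}d_k^{1/4}\leq C\epsilon d^{1/4}$. Otherwise let $k$ be the first index with $d_k\geq\theta/8$. The sup bound in $\Phi_{k-1}$ (in $\Phi$, if $k=0$) bounds the difference by $C\epsilon\theta^{k/3}$. This is again at most $C\epsilon d^{1/4}$, because $\theta^{k(1+\gamma)}\leq Cd$.
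\end{proof}

We fix an absolute $\epsilon_0\leq\epsilon_1$ for which the bound in Proposition \ref{prop:holder} is at most $1/10$, and call a box {\bf good} if it is $\epsilon_0$-good. We will decrease $\epsilon_0$ once more in Lemma \ref{lem:barrier}. For a good box of height $t$, at every point of $\Phi(Q_{2/3})$ we have $W\approx\lambda_\Phi/a_\Phi^2$. Therefore
\begin{equation}\label{eqn:param}
	a_\Phi\approx\frac{t\sqrt{f(t)e^h}}{W},\qquad \lambda_\Phi\approx\frac{t^2f(t)e^h}{W},\qquad \abs{dw}^2\leq C\Bigl(\frac{g}{\lambda_\Phi}+\abs{d\zeta}^2\Bigr).
\end{equation}

\section{The regularity scale}\label{sec:scale}

\subsection{The definition}

\begin{defn}
	For $y\in\B_2$, let $\sigma(y)$ be the supremum of $2\abs{z(y)}$ and of the heights of all good boxes $\Phi$ with $y\in\Phi(Q_{1/2})$. A good box $\Phi$ of height $t$ {\bf covers} $y$ if $y\in\Phi(Q_{0.6})$ and $t\geq\sigma(y)/2$.
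\end{defn}

\begin{lem}\label{lem:sigma}
	\begin{enumerate}[(i)]
		\item $\sigma$ is positive and lower semicontinuous.
		\item If $\Phi$ is a good box of height $t$, then $\sigma\geq\theta t/2$ on $\Phi(Q_{3/4})$.
		\item If $\Phi$ has height $t$ and covers some point, then $\sigma\approx t$ on $\Phi(Q_{2/3})$.
		\item If $y$ is not covered by any box, then $\sigma=2\abs{z}$ in a neighborhood of $y$.
	\end{enumerate}
\end{lem}

\begin{proof}
	(i) Semicontinuity is clear. Since $u$ is smooth and strictly plurisubharmonic, its Taylor expansion gives small good boxes centered at any point of $D$.

	(ii) Let $y=\Phi(\zeta,w)$. If $\abs{\zeta}>\theta/4$, use $\sigma\geq2\abs{z}$. Otherwise, the box given by Lemma \ref{lem:improve} with $w_0=w$ satisfies $y\in\Phi'(Q_{1/2})$.

	(iii) Let $\Phi$ cover $y$, and suppose that $\sigma(y')>2Mt$ at some $y'\in\Phi(Q_{2/3})$, with $M$ large. There is a good box $\Psi$ of height $t'\geq Mt$ with $y'\in\Psi(Q_{1/2})$. We have
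	\begin{equation*}
		\Psi^{-1}\circ\Phi(\zeta,w)=\Bigl(\frac{t}{t'}\zeta,\ G(\zeta)+\frac{a_\Phi}{a_\Psi}w\Bigr)
	\end{equation*}
	with $G$ holomorphic, and $a_\Phi/a_\Psi\leq C/M$ by \eqref{eqn:param} at $y'$. The orthogonal complement of $\partial_\xi$ does not depend on the box, so
	\begin{equation*}
		G'-\frac{a_\Phi}{a_\Psi}V_\Phi=-\frac{t}{t'}V_\Psi .
	\end{equation*}
	Hence the differential of $\Psi^{-1}\circ\Phi$ is at most $C/M$ at each point of $Q_{2/3}$ that is mapped into $Q_{2/3}$. Following segments from $\Phi^{-1}(y')$, we get $\Phi(Q_{2/3})\subset\Psi(Q_{2/3})$. Then (ii) gives $2t\geq\sigma(y)\geq\theta Mt/2$, which is false for large $M$. The lower bound is (ii).

	(iv) If $\sigma(y)>2\abs{z(y)}$, then $y$ is covered by definition. So $\sigma(y)=2\abs{z(y)}>0$. Suppose that $y_i\to y$ and $\sigma(y_i)>2\abs{z(y_i)}$. Then $y_i\in\Phi_i(Q_{1/2})$ for good boxes of heights larger than $2\abs{z(y_i)}$. By Lemma \ref{lem:size}, $y\in\Phi_i(Q_{0.6})$ for large $i$, and so $y$ is covered.
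\end{proof}

The a priori estimate behind Theorem \ref{thm:main1} is the following.

\begin{thm}\label{thm:key}
	There is an absolute constant $\gamma_0>0$ such that, if $\gamma\leq\gamma_0$, then $\inf_{0<\delta\leq1}\sigma(p)>0$.
\end{thm}

Let us first see how Theorem \ref{thm:main1} follows, with $\beta_0=1+\gamma_0$. For each $\delta$ there is a good box with $p\in\Phi(Q_{1/2})$ whose height is bounded below independently of $\delta$. By Lemma \ref{lem:size} and Proposition \ref{prop:holder}, on a fixed neighborhood of $p$ the functions $W$, $1/W$ and $V$ are bounded in $C^{1/4}$ uniformly in $\delta$. Letting $\delta\to0$ in \eqref{eqn:WV} gives \eqref{eqn:cone}.

For the last assertion, let $V_r$ be the mollification at scale $r$ of the limit function $V(0,\cdot)$, and put $w=\xi+zV_{\abs{z}}(\xi)$. Then $dw=d\xi+Vdz+O(\abs{z}^{1/4})$ in the Euclidean norm. So $(z,w)$ are $C^1$ coordinates, and the error has $g$-norm $O(\abs{z}^{1/4-\gamma})$. This proves Theorem \ref{thm:main1}.

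\subsection{The choice of a point}\label{subsec:choice}
We prove Theorem \ref{thm:key} by contradiction. If it fails, there is a sequence of data with $\gamma\to0$, for each of which $\inf_\delta\sigma(p)=0$. For each member we choose $\delta$ so that $\sigma(p)$ is extremely small. Precisely, we require
\begin{equation}\label{eqn:absorb}
	\Lambda\,\sigma(p)^{1/1000}\leq\gamma
\end{equation}
for each of the finitely many constants $\Lambda$ that occur below. Until the end of Section \ref{sec:proof}, limits and $o(1)$ refer to this sequence, and we pass to subsequences freely.

\begin{lem}\label{lem:choice}
	There are a point $x\in\B_1$ and a box $\Phi$ covering $x$, of height $\tau\leq\Lambda\sigma(p)^{1/2}$, such that on the closure of the Euclidean ball $\Omega=\set{\abs{y-x}<\tau^{1/3}}\subset\B_1$ we have
	\begin{equation}\label{eqn:nearmax}
		\log\frac{W}{W(x)}\leq4\gamma\log^+\frac{\sigma}{\tau}+C\gamma .
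	\end{equation}
	Moreover, $W/W(x)\to1$ uniformly on $\Phi(Q_{2/3})$.
\end{lem}

\begin{proof}
	Let $d=1-\abs{z}^2-\abs{\xi}^2$ and consider on $\B_1$ the function
	\begin{equation*}
		\mathcal G=\log W+\abs{z}^{1/2}+4\gamma\log\frac{d^4}{\sigma}.
	\end{equation*}
	It is upper semicontinuous and tends to $-\infty$ at the boundary, so it has a maximum point $x$.

	The point $p$ is covered by some box $\Phi_p$. At $\Phi_p(1/2,0)$ we have $\abs{z}\approx\sigma\approx\sigma(p)$, and hence $W\geq\Lambda^{-1}\sigma(p)^{2\gamma}$ by \eqref{eqn:local}. Thus $\mathcal G(x)\geq-2\gamma\log\sigma(p)-\Lambda$. Since $W\leq\Lambda$,
	\begin{equation}\label{eqn:sx}
		\sigma(x)\leq\Lambda\sigma(p)^{1/2}d(x)^4\leq d(x)^4 .
	\end{equation}

	Suppose that $x$ is not covered. Then $\sigma=2\abs{z}$ near $x$, so $\mathcal G$ is smooth there and $\log\sigma$ is pluriharmonic. By \eqref{eqn:local}, $\Lambda^{-1}I\leq(u^{i\bar j})\leq\Lambda\abs{z}^{-2\gamma}I$. By \eqref{eqn:sx}, $d^{-2}\leq\abs{z}^{-1/2}$ at $x$. So \eqref{eqn:AY} gives, at $x$,
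	\begin{equation*}
		\triangle\mathcal G\geq\Lambda^{-1}\abs{z}^{-3/2}-\Lambda\abs{z}^{-1/2-2\gamma}>0,
	\end{equation*}
	which is impossible. Hence $x$ is covered by a box $\Phi$ of height $\tau\approx\sigma(x)$. By \eqref{eqn:sx}, $d(x)\geq c\tau^{1/4}$, so $d\approx d(x)$ on $\overline\Omega$. Now \eqref{eqn:nearmax} follows from $\mathcal G\leq\mathcal G(x)$.

	By Proposition \ref{prop:holder}, $W_\Phi$ and $V_\Phi$ converge uniformly on $Q_{2/3}$. After subtracting pluriharmonic functions, $U_\Phi$ converges to a solution of $\det U=1$ with H\"older continuous complex Hessian. This solution is smooth, and $\log U_{w\bar w}$ is subharmonic by \eqref{eqn:AY}. Since $\Phi(Q_{2/3})\subset\Omega$, \eqref{eqn:nearmax} shows that $U_{w\bar w}$ attains its maximum at the limit of $\Phi^{-1}(x)$, which is an interior point. So it is constant.
\end{proof}

We put
\begin{equation*}
	\lambda_0=\frac{\tau^2f(\tau)e^{h(x)}}{W(x)}\approx\lambda_\Phi,\qquad a_0=\sqrt{\frac{\lambda_0}{W(x)}}\approx a_\Phi .
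\end{equation*}
Comparing $W(x)$ with $W(\Phi(1/2,0))$ and using \eqref{eqn:local}, we get
\begin{equation}\label{eqn:lambda}
	\Lambda^{-1}f(\tau)\leq W(x)\leq\Lambda,\qquad \Lambda^{-1}\tau^{2+2\gamma}\leq\lambda_0\leq\Lambda\tau^2 .
\end{equation}
Finally, suppose that a point of $\overline\Omega$ is covered by a box $\Psi$ of height $t\geq c\tau$. Then \eqref{eqn:param} and \eqref{eqn:nearmax} give
\begin{equation}\label{eqn:large}
	a_\Psi\geq c\,(t/\tau)^{1/2}a_0,\qquad \lambda_\Psi\geq c\,(t/\tau)\lambda_0 .
\end{equation}

\begin{rem}\label{rem:dim}
	Dimension two enters at this point. By \eqref{eqn:WV}, the single function $W$ controls both the gradient of $z$ and the metric on the level sets of $z$. In higher dimensions the latter is a matrix, and we do not know how to make it almost maximal in all directions at once.
\end{rem}

\section{A nearby metric with Ricci curvature bounded below}\label{sec:ricci}

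Set $N=\gamma^{-1/8}$ and $T=N\lambda_0$. On $X$ define
\begin{equation*}
	\omega'=\omega+\frac{T}{\tau}\omega_0,\qquad \Theta=f(\tau)e^{F_\delta}\omega_0^2,\qquad \hat f=\frac{(\abs{s}^2+\delta^2)^\gamma}{f(\tau)},
\end{equation*}
so that $\omega^2=\hat f\,\Theta$. By the theorem of Aubin and Yau \cite{Ya}, there is a smooth function $v$ with
\begin{equation}\label{eqn:v}
	\tilde\omega=\omega'+T\,dd^cv>0,\qquad \tilde\omega^2=e^v\Theta .
\end{equation}
Let $u_0$ be a potential of $\omega_0$ on $\B_2$ with $\abs{u_0(y)}\leq\Lambda\abs{y-x}^2$. Then $\tilde u=u+T(u_0/\tau+v)$ is a potential of $\tilde\omega$, and $\det\tilde u=f(\tau)e^{h+v}$. We write $\tilde W=\tilde u_{\xi\bar\xi}$. The rescaled metric $\tilde\omega/\lambda_0$ is denoted by $\hat g$, and its distance, balls and Laplacian by $\hat d$, $\hat B$ and $\hat\triangle$.

\subsection{Rough estimates}

\begin{lem}\label{lem:rough}
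	On $X$ we have
	\begin{enumerate}[(i)]
		\item $\Ric(\tilde\omega)\geq-\tilde\omega/T$, so that the Ricci curvature of $\hat g$ is at least $-C/N$;
		\item $v\geq\log\hat f$ and $4\gamma\log\tau-\Lambda\leq v\leq\Lambda-2\gamma\log\tau$;
		\item $\Lambda^{-1}\tau^{6\gamma}\omega_0\leq\tilde\omega\leq\Lambda\omega_0$.
	\end{enumerate}
\end{lem}

\begin{proof}
	(i) We have $\Ric(\tilde\omega)=\Ric(\Theta)+(\omega'-\tilde\omega)/T$, while $\Ric(\Theta)\geq-\Lambda\omega_0$ and $\omega'/T\geq\omega_0/\tau$.

	(ii) At a minimum of $v-\log\hat f$ we have $\tilde\omega\geq\omega$, because $dd^c\log\hat f\geq-\Lambda\omega_0$. So $v\geq\log\hat f$. At a maximum of $v$ we have $\tilde\omega\leq\omega'\leq\Lambda\omega_0$, which gives the upper bound. At a minimum of $v-\gamma\log(\abs{s}^2+\tau^4)$ we have
	\begin{equation*}
		\tilde\omega\geq\omega+\frac{T}{2\tau}\omega_0+T\gamma\frac{\tau^4\sqrt{-1}\,\nabla s\wedge\overline{\nabla s}}{(\abs{s}^2+\tau^4)^2}.
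	\end{equation*}
	If $\abs{s}\geq\tau^2$ there, then $e^v\geq\hat f\geq c(\abs{s}^2+\tau^4)^\gamma$. If $\abs{s}\leq\tau^2$, then $e^v\geq\Lambda^{-1}T^2\tau^{-5}\geq\Lambda^{-1}$ by \eqref{eqn:lambda}. In both cases the minimum is at least $-\Lambda$.

	(iii) Write $\tilde\omega=(1+T/\tau)\omega_0+dd^c\tilde\varphi$ with $\tilde\varphi=\varphi_\delta+Tv$. By (ii), $\abs{\tilde\varphi}\leq\Lambda$. Let $S=\tr_{\omega_0}\tilde\omega$. The Aubin--Yau inequality and the formula for $\Ric(\tilde\omega)$ give
	\begin{equation*}
		\triangle_{\tilde\omega}(\log S-A\tilde\varphi)\geq\frac1T\Bigl(1-\frac{\Lambda}{S}\Bigr)-2A,
	\end{equation*}
	where $A$ depends only on $\omega_0$. Since $T$ is small, $S\leq2\Lambda$ at the maximum of $\log S-A\tilde\varphi$. This proves the upper bound. The lower bound follows from it, since $\tilde\omega^2\geq\Lambda^{-1}\tau^{6\gamma}\omega_0^2$.
\end{proof}

\subsection{A maximum principle}
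Fix a smooth convex function $\vartheta$ that vanishes on $(-\infty,0]$ and has slope $1$ on $[1,\infty)$. On $\overline\Omega$ put
\begin{equation*}
	L=\vartheta\Bigl(\log\frac{\sigma}{\tau}\Bigr),\qquad q(y)=\tau^{-5/6}\abs{y-x}^2 .
\end{equation*}
Then $L$ is lower semicontinuous and differs from $\log^+(\sigma/\tau)$ by at most $1$. Although $L$ is not smooth, it can be used as a barrier.

\begin{lem}\label{lem:barrier}
	Let $\gamma\leq\varepsilon\leq1$, and let $\chi\leq\tau^{-1/10}$ be a smooth function on $\overline\Omega$. Suppose that $m=\sup_{\overline\Omega}(\chi-\varepsilon L-q)\geq0$. Then there is a point of $\Omega$ at which
	\begin{equation*}
		\chi\geq m+\varepsilon L-C_1\varepsilon,\qquad dd^c\chi\leq C_1\varepsilon\,\omega'/\lambda_0,
	\end{equation*}
	where $C_1$ is an absolute constant.
\end{lem}

\begin{proof}
	Note that $dd^cq\leq\varepsilon\omega'/\lambda_0$, because $\omega'/\lambda_0\geq\omega_0/\tau$. The supremum is attained at a point $y$, and $y\in\Omega$ because $q=\tau^{-1/6}$ on $\partial\Omega$.

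	{\bf If $y$ is not covered,} then $L=\vartheta(\log(2\abs{z}/\tau))$ near $y$. Its complex Hessian vanishes unless $\abs{z}\approx\sigma\approx\tau$. In that range, \eqref{eqn:WV} and \eqref{eqn:nearmax} give
	\begin{equation*}
		dd^cL\leq\frac{CW}{\tau^2fe^h}\,\omega\leq\frac{C}{\lambda_0}\omega .
	\end{equation*}
	So $y$ is the required point.

	{\bf If $y$ is covered} by a box $\Psi$ of height $t$, then $\sigma\approx t$ on $\Psi(Q_{2/3})$. If $t\leq c\tau$ with $c$ small, then $L=0$ near $y$ and we are done. Otherwise $\lambda_\Psi\geq c\lambda_0$ by \eqref{eqn:large}. Since $\Psi$ is good, $\omega/\lambda_\Psi$ has a potential $\phi$ on $\Psi(Q_1)$ which differs by at most $C(\epsilon_0+\gamma)$ from the squared distance to $y$ in the coordinates of $\Psi$. Taking $\epsilon_0$ small, we have $\phi\geq\phi(y)+1/300$ on $\Psi(\partial Q_{2/3})$. The oscillation of $L$ on $\Psi(Q_{2/3})\cap\overline\Omega$ is at most $C$, so
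	\begin{equation*}
		\chi-q\leq(\chi-q)(y)+C\varepsilon
	\end{equation*}
	on this set. Hence, for a large absolute constant $A$, the maximum of $\chi-q-A\varepsilon\phi$ over $\Psi(\overline Q_{2/3})\cap\overline\Omega$ is attained neither on $\Psi(\partial Q_{2/3})$ nor on $\partial\Omega$. Both inequalities hold at the maximum point.
\end{proof}

\subsection{Scale invariant estimates}

\begin{prop}\label{prop:est}
	On $\Omega$ we have
	\begin{align}
		v&\leq\gamma^{1/2}L+q+C\gamma^{3/8},\label{eqn:est1}\\
		\log\frac{\tilde W}{W(x)}&\leq\gamma^{1/2}L+q+C\gamma^{3/8}(1+v-\log\hat f).\label{eqn:est2}
	\end{align}
	Moreover, if $\hat B(y,R)\subset\Omega$, then
	\begin{equation}\label{eqn:est3}
		\avg_{\hat B(y,R)}L\leq C(R)\bigl(1+L+q+N(v-\log\hat f)\bigr)(y).
	\end{equation}
\end{prop}

\begin{proof}
	We apply Lemma \ref{lem:barrier} three times. In each case the rough upper bound on $\chi$ comes from Lemma \ref{lem:rough}, and it suffices to bound $m$, which we may assume to be nonnegative. Put $\varepsilon'=C_1\gamma^{3/8}$, so that $C_1\gamma^{1/2}/\lambda_0=\varepsilon'/T$.

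	For \eqref{eqn:est1}, take $\chi=v$ and $\varepsilon=\gamma^{1/2}$. At the point given by the lemma, $\tilde\omega\leq(1+\varepsilon')\omega'$. Since $T/\tau\leq\Lambda\tau$, we have $(\omega')^2\leq(\hat f+\gamma)\Theta$. Also $\log\hat f\leq2\gamma(L+1)$, because $\sigma\geq2\abs{z}$. So $v\leq2\gamma L+C\gamma^{3/8}$ at that point, and $m\leq C\gamma^{3/8}$.

	For \eqref{eqn:est2}, take $\varepsilon=\gamma^{1/2}$ and
	\begin{equation*}
		\chi=\log\frac{\tilde W}{W(x)}-\varepsilon'(v-\log\hat f).
	\end{equation*}
	By \eqref{eqn:AY} applied to $\tilde u$, and by \eqref{eqn:v},
	\begin{equation*}
		T\triangle_{\tilde\omega}\log\tilde W\geq\frac{T(h+v)_{\xi\bar\xi}}{\tilde W}\geq1-\frac{W+\Lambda\tau}{\tilde W},\qquad T\triangle_{\tilde\omega}v=2-\tr_{\tilde\omega}\omega' .
	\end{equation*}
	The function $\log\hat f$ is plurisubharmonic on $\Omega$. Hence
	\begin{equation*}
		T\triangle_{\tilde\omega}\chi\geq1-\frac{W+\Lambda\tau}{\tilde W}-2\varepsilon'+\varepsilon'\tr_{\tilde\omega}\omega' .
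	\end{equation*}
	At the point given by the lemma, the left hand side is at most $\varepsilon'\tr_{\tilde\omega}\omega'$. So $(1-2\varepsilon')\tilde W\leq W+\Lambda\tau$ there. By \eqref{eqn:nearmax}, \eqref{eqn:lambda} and $v\geq\log\hat f$, we get $\chi\leq4\gamma L+C\gamma^{3/8}$ at that point. Again $m\leq C\gamma^{3/8}$.

	For \eqref{eqn:est3}, let $L_1$ be any smooth function supported in $\Omega$ with $0\leq L_1\leq L$. Solve $\Xi-\hat\triangle\Xi=L_1$ on $X$, so that $0\leq\Xi\leq\sup L\leq C\log(1/\tau)$. Take $\varepsilon=1$ and $\chi=\Xi-C_1N(v-\log\hat f)$. Then
	\begin{equation*}
		\hat\triangle\chi\geq\Xi-L-2C_1+C_1\tr_{\tilde\omega}\omega' .
	\end{equation*}
	At the point given by the lemma, $\hat\triangle\chi\leq C_1\tr_{\tilde\omega}\omega'$, so $\chi\leq\Xi\leq L+2C_1$. Hence $m\leq3C_1$, that is,
	\begin{equation*}
		\Xi\leq3C_1+L+q+C_1N(v-\log\hat f)\qquad\text{on }\Omega .
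	\end{equation*}
	Now apply (R3) and let $L_1$ increase to $L$ on $\Omega$.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:proof}

We keep the notation of the last two sections and write $\zeta=z/\tau$. In the coordinates $(\zeta,\xi/a_0)$, the volume density of $\hat g$ is $e^{v+h-h(x)}$, and
\begin{equation}\label{eqn:norms}
	\abs{a_0\partial_\xi}^2_{\hat g}=\frac{\tilde W}{W(x)},\qquad \abs{\nabla\zeta}^2_{\hat g}=\frac{\tilde W}{W(x)}e^{-v-h+h(x)} .
\end{equation}
All points considered below lie within Euclidean distance $\tau^{9/10}$ of $x$. This follows from Lemma \ref{lem:size} for points near the box $\Phi$, and from Lemma \ref{lem:rough}(iii) for points at bounded $\hat d$-distance from them. So they lie in $\Omega$, and at these points
\begin{equation}\label{eqn:negl}
	Nq=o(1),\qquad h-h(x)=o(1),\qquad \frac{\tilde u-u}{\lambda_0}=Nv+o(1).
\end{equation}
Our aim is to find a good box much higher than $\Phi$.

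\medskip
{\bf Step 1: the fibers through the box.}
For fixed $R$, let
\begin{equation*}
	\mathcal F_R=\Phi\bigl(\set{\abs{\zeta}\leq0.6,\ \abs{w}\leq R}\bigr).
\end{equation*}
We claim that $L$ is bounded on $\mathcal F_R$ along the sequence. If not, there are points $y=\Phi(\zeta,w)\in\mathcal F_R$ with $\sigma(y)/\tau\to\infty$. Choose good boxes $\Psi$ of height at least $\sigma(y)/2$ with $y\in\Psi(Q_{1/2})$. By \eqref{eqn:large}, $a_\Phi/a_\Psi\to0$, so $\Phi(\zeta,0)\in\Psi(Q_{3/4})$. Lemma \ref{lem:sigma}(ii) then contradicts $\sigma(\Phi(\zeta,0))\approx\tau$.

On $\mathcal F_R\cap\set{\abs{\zeta}\geq1/10}$ we have $\log\hat f\geq-C\gamma$. So Lemma \ref{lem:rough}(ii), \eqref{eqn:est1} and \eqref{eqn:est2} give, uniformly on this set,
\begin{equation}\label{eqn:fiber}
	Nv\to0,\qquad \tilde W\leq(1+o(1))W(x).
\end{equation}
Let $\mathcal D=\set{\abs{\zeta-1/4}<1/20}$ and $\mathcal A=\Phi(\mathcal D\times\set{\abs{w}<1/2})$. We give $\mathcal A$ the Lebesgue measure of the coordinates $(\zeta,w)$. By \eqref{eqn:negl} and \eqref{eqn:fiber}, $(\tilde u-u)/\lambda_0\to0$ uniformly on a fixed neighborhood of $\overline{\mathcal A}$ in these coordinates. This has two consequences.

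First, $\tilde W/W(x)\to1$ weakly on $\mathcal A$, by the last assertion of Lemma \ref{lem:choice}. Because of the upper bound in \eqref{eqn:fiber}, the convergence also holds in measure.

Second, the Euclidean trace of $\hat g$ has bounded integral over $\mathcal A$. Since $\mathcal A$ is convex in these coordinates, integration along segments gives $\int_{\mathcal A}\int_{\mathcal A}\hat d^{\,2}\leq C$.

Hence we can choose $x_1\in\mathcal A$ with
\begin{equation}\label{eqn:x1}
	\frac{\tilde W(x_1)}{W(x)}\to1,\qquad \int_{\mathcal A}\hat d(x_1,\cdot)^2\leq C.
\end{equation}
From now on all $\hat g$-balls are centered at $x_1$.

\medskip
{\bf Step 2: $\zeta$ is a splitting function.}
By \eqref{eqn:est3} and \eqref{eqn:fiber}, $\avg_{\hat B_R}L\leq C(R)$ for each $R$. The function $\log^+\abs{\zeta}$ is subharmonic and at most $L+1$. So (R1) and (R4) show that $\zeta$ and $\nabla\zeta$ are bounded on each fixed ball.

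In particular $\log\hat f\leq C(R)\gamma$ on $\hat B_R$. This function is subharmonic and is at least $-C\gamma$ at $x_1$, so it tends to $0$ in mean by (R2). Lemma \ref{lem:rough}(ii), \eqref{eqn:est1} and \eqref{eqn:est2} now give
\begin{equation}\label{eqn:mean}
	\avg_{\hat B_R}\Bigl(\abs{v}+\log^+\frac{\tilde W}{W(x)}\Bigr)\to0 .
\end{equation}
By \eqref{eqn:norms}, $(\abs{\nabla\zeta}^2-1)^+\to0$ in mean. The Bochner formula gives
\begin{equation*}
	\hat\triangle\abs{\nabla\zeta}^2\geq c\abs{\nabla^2\zeta}^2-o(1)
\end{equation*}
on each fixed ball. Hence $\abs{\nabla\zeta}^2\leq1+o(1)$ there, by (R1). On the other hand $\abs{\nabla\zeta}^2(x_1)\to1$, by \eqref{eqn:norms}, \eqref{eqn:fiber} and \eqref{eqn:x1}. So (R2) shows that $\abs{\nabla\zeta}^2\to1$ in mean. Integrating the Bochner formula against the cut-off functions of \cite{CC1}, whose Laplacians are bounded, we get $\avg_{\hat B_R}\abs{\nabla^2\zeta}^2\to0$.

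By (R5), $(X,\hat g,x_1)$ converges to $Z=\C\times Y$, and $\zeta$ converges to the projection.

\medskip
{\bf Step 3: the limit is Euclidean.}
Fix large numbers $K$ and $R$. By \eqref{eqn:x1}, outside a subset of $\mathcal D$ of relative area at most $C/K^2$, the fiber of $\mathcal A$ over $\zeta$ contains a point within distance $K$ of $x_1$. Consider the disc of radius $Ra_0$ in the $\xi$ direction about such a point. By \eqref{eqn:norms} and \eqref{eqn:fiber}, it lies in $\hat B_{K+R+1}$, and the volume density on it tends to $1$. Therefore
\begin{equation*}
	\mathrm{Vol}\bigl(\hat B_{K+R+1}\cap\set{\zeta\in\mathcal D}\bigr)\geq\bigl(1-C/K^2-o(1)\bigr)\abs{\mathcal D}\,\pi R^2 .
\end{equation*}
In particular the sequence is not collapsed. The measure $\mathcal H^4$ on $Z$ is invariant under translations of $\C$, so it is the product of the area measure with a measure $\nu$ on $Y$. By (R6), the ball of radius $K+R+2$ about the base point of $Y$ has $\nu$-measure at least $(1-C/K^2)\pi R^2$. Letting $R\to\infty$ and then $K\to\infty$, we see that the asymptotic volume ratio of $Z$ is at least $1$. By the Bishop--Gromov inequality and (R6), $Z=\mathbb R^4$.

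\medskip
{\bf Step 4: a large box for $\tilde\omega$.}
Take the charts given by (R7), centered at $x_1$. In these charts $\zeta$ converges to a holomorphic function which is the projection onto an isometric factor $\C$. So the limit is affine, with gradient of length one. After a unitary change, we get holomorphic coordinates $(\zeta,\omega_1)$ on larger and larger balls, with $\omega_1(x_1)=0$, in which $\hat g$ has potentials converging to $\abs{\zeta}^2+\abs{\omega_1}^2$. To avoid confusion with the K\"ahler forms, we write $\mathsf w$ for the coordinate $\omega_1$.

Let $J=a_0\,\partial\mathsf w/\partial\xi$, the derivative being taken with $z$ fixed. By (R4) and \eqref{eqn:norms}, $\abs{J}^2\leq C(R)\tilde W/W(x)$ on $\hat B_R$. By \eqref{eqn:mean} and (R1), the holomorphic function $J$ is locally bounded. So it converges locally uniformly to some $J_\infty$. If $dA$ is the Lebesgue measure of the coordinates $(\zeta,\mathsf w)$, then
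\begin{equation*}
	e^{-v-h+h(x)}\abs{J}^2\,d\mathrm{Vol}_{\hat g}=dA .
\end{equation*}
The measures $d\mathrm{Vol}_{\hat g}$ converge weakly to $dA$, since the potentials converge uniformly \cite{BT}. On compact sets off the axis, $e^{-v}\leq1/\hat f$ is bounded, and it tends to $1$ in $d\mathrm{Vol}_{\hat g}$-measure by \eqref{eqn:mean}. Hence $\abs{J_\infty}=1$, and after rotating $\mathsf w$ we have $J\to1$.

Let $\ell_1(\zeta)$ be the value of $\xi$ at the point with coordinates $(\zeta,\mathsf w)=(\zeta,0)$, and put
\begin{equation*}
	\Phi_1(\zeta,w)=(\tau\zeta,\ \ell_1(\zeta)+a_0w).
\end{equation*}
Since $a_0\partial_\xi=J\partial_{\mathsf w}$, we have $\mathsf w\circ\Phi_1\to w$ locally uniformly on $\C^2$. So there are pluriharmonic functions $H$ with
\begin{equation*}
	\lambda_0^{-1}\tilde u\circ\Phi_1-H\to\abs{\zeta}^2+\abs{w}^2
\end{equation*}
locally uniformly. Note that $x_1=\Phi_1(\zeta_1,0)$ with $\zeta_1\in\mathcal D$.

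\medskip
{\bf Step 5: a large box for $\omega$.}
Put $U=\lambda_0^{-1}u\circ\Phi_1-H$. By \eqref{eqn:negl}, locally uniformly on $\C^2$,
\begin{equation}\label{eqn:U}
	U=\abs{\zeta}^2+\abs{w}^2-Nv\circ\Phi_1+o(1).
\end{equation}
Since $v\geq\log\hat f$ and $N\gamma\to0$, we get
\begin{equation}\label{eqn:Uupper}
	U\leq\abs{\zeta}^2+\abs{w}^2+o(1)
\end{equation}
on compact sets off the axis. By the maximum principle on small discs transverse to the axis, \eqref{eqn:Uupper} holds on all compact sets. Also $U(\zeta_1,0)$ is bounded below, by \eqref{eqn:fiber}. Hence $dd^cU$ has bounded mass on each compact set.

{\bf Claim.} For each $R\geq2$, $L$ is bounded on $\Phi_1(Q_R)$ along the sequence.

Suppose that there are points $y\in\Phi_1(Q_R)$ with $\sigma(y)/\tau\to\infty$. Choose good boxes $\Psi$ of height $t\geq\sigma(y)/2$ with $y\in\Psi(Q_{1/2})$. By \eqref{eqn:large}, $\lambda_\Psi/\lambda_0\to\infty$ and $a_0/a_\Psi\to0$. On $Q_{2R}$ we have
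\begin{equation*}
	\Psi^{-1}\circ\Phi_1(\zeta,w)=\Bigl(\frac{\tau}{t}\zeta,\ G(\zeta)+\frac{a_0}{a_\Psi}w\Bigr)
\end{equation*}
with $G$ holomorphic. Then $\abs{G(\zeta(y))}\leq1/2+o(1)$. Also $\abs{G(\zeta_1)}\geq3/4$, by Lemma \ref{lem:sigma}(ii) and $\sigma(x_1)\approx\tau$. It follows that
\begin{equation}\label{eqn:area}
	\liminf\int_{\set{\abs{\zeta}<2R,\ \abs{G}<0.6}}\abs{G'}^2>0 .
\end{equation}
Indeed, otherwise the image of $G$ would cover a vanishing fraction of the disc of radius $0.6$. Then $G$ would omit three uniformly separated values, and by Montel's theorem it would converge to a meromorphic function. The limit is not constant and takes a value of modulus at most $1/2$, so the integral could not tend to zero.

Apply the last inequality of \eqref{eqn:param} to $\Psi$. With \eqref{eqn:area}, it shows that each disc $\set{\abs{\zeta}<2R}\times\set{w}$, $\abs{w}<1$, has $dd^cU$-area at least a fixed positive multiple of $\lambda_\Psi/\lambda_0$. This contradicts the bound on the mass, and proves the claim.

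By the claim and \eqref{eqn:est1}, $Nv\leq o(1)$ on $\Phi_1(Q_R)$. So \eqref{eqn:U} and \eqref{eqn:Uupper} show that $U\to\abs{\zeta}^2+\abs{w}^2$ uniformly on $Q_R$. The box $\Phi_2(\zeta,w)=\Phi_1(R\zeta,Rw)$ has height $R\tau$ and $\lambda_{\Phi_2}=(1+o(1))R^2\lambda_0$. Hence $E(\Phi_2)\to0$, and $\Phi_2$ is eventually good. Since $x_1\in\Phi_2(Q_{1/2})$, we get $\sigma(x_1)\geq R\tau$. But $\sigma(x_1)\leq C\tau$ with an absolute constant $C$, and $R$ is arbitrary. This contradiction proves Theorem \ref{thm:key}. \qed

\section{Cone angles larger than $3\pi$}\label{sec:example}

In this section we prove Theorem \ref{thm:main2}. Now $\gamma=\beta-1>1/2$, and constants may depend on $\beta$ and on the surface constructed below. Put
\begin{equation*}
	b=2\beta-1>2,\qquad P=\abs{w}^2+\abs{\zeta}^{2b}/b^2 .
\end{equation*}
The idea is that on $X_b$ the function $z^2$ has degree $2/b<1$. So the curve $z^2=\eta\xi$ looks more and more like a double line at small scales. We say that a function on $Q_1$ is \emph{$\epsilon$-close to $P$} if it differs from $P$ by at most $\epsilon$ after subtracting a pluriharmonic function.

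\begin{lem}\label{lem:improve2}
	There are $\theta,\alpha_0,\epsilon_1\in(0,1)$ with the following property. Let $\epsilon\leq\epsilon_1$. Let $U$ be a continuous plurisubharmonic function on $Q_1$ which is even in $\zeta$, is $C^2$ on $\set{\abs{\zeta}>\epsilon}$, is $\epsilon$-close to $P$, and satisfies $\bigl\Vert\det U-\abs{\zeta}^{2b-2}\bigr\Vert_{C^1}\leq\epsilon^3$. Then there are $m>0$ and an even polynomial $\pi(\zeta)$ of degree at most $b$, with $\pi(0)=0$, such that $m-1$ and the coefficients of $\pi$ are bounded by $C\epsilon$, and
	\begin{equation*}
		m^{-1}\theta^{-2b}\,U\bigl(\theta\zeta,\ \pi(\theta\zeta)+m\theta^bw\bigr)
	\end{equation*}
	is $\frac12\theta^{\alpha_0}\epsilon$-close to $P$.
\end{lem}

\begin{proof}
	Fix $\theta$ and argue by contradiction with $\epsilon\to0$. By Lemma \ref{lem:linear}, modulo pluriharmonic functions $U=P+\epsilon\phi+o(\epsilon)$ locally uniformly. Here $\phi$ is harmonic on $X_b$ and $\abs{\phi}\leq1$. We may take the pluriharmonic functions to be even in $\zeta$, so that $\phi$ is even.

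	The harmonic $X_b$-polynomials of degree at most $2$ are spanned by pluriharmonic functions, by $\abs{w}^2-\abs{\zeta}^{2b}/b^2$, and by $\zeta^k\bar w$ with $1\leq k\leq b$ and their conjugates. So (M3) gives, for some $\alpha_0>0$ and modulo pluriharmonic functions,
	\begin{equation*}
		\phi=A\bigl(\abs{w}^2-\abs{\zeta}^{2b}/b^2\bigr)+2\re\bigl(\pi_0(\zeta)\bar w\bigr)+O(d^{2+\alpha_0}).
	\end{equation*}
	The polynomial $\pi_0$ is even, has degree at most $b$ and vanishes at $0$. Put $m=(1+\epsilon A)^{-1}$ and $\pi=-\epsilon\pi_0$. On $\set{\abs{\zeta}\leq\theta,\ \abs{w}\leq2\theta^b}$ we have $d\leq C\theta^b$. Hence on this set, modulo pluriharmonic functions,
	\begin{equation*}
		U=m^{-1}\abs{w-\pi(\zeta)}^2+m\abs{\zeta}^{2b}/b^2+O\bigl(\theta^{b(2+\alpha_0)}\epsilon\bigr)+o(\epsilon).
	\end{equation*}
	The rescaled function is therefore $(C\theta^{b\alpha_0}+o(1))\epsilon$-close to $P$. Since $b>1$, this is a contradiction for small $\theta$.
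\end{proof}

\subsection{The example}
Let $\Sigma$ be the smooth hyperelliptic curve $\mathsf y^2=1-\mathsf x^{2n}$, with $n>2+2\gamma$, and let $X=\Sigma\times\Sigma$. Denote the function $\mathsf x$ on the two factors by $z$ and $\xi$. Both have simple zeros and poles. The curves
\begin{equation*}
	D_\eta=\set{z^2=\eta\xi}
\end{equation*}
form a pencil, cut out by sections $s_\eta$ of a fixed line bundle. For $\eta\neq0$ they are smooth at the base points. So by Bertini's theorem they are smooth for all small $\eta\neq0$. The class $K_X-\gamma D_\eta$ has degrees $2n-4-4\gamma$ and $2n-4-2\gamma$ on the two factors, so it is ample.

Choose a product metric $\omega_0$ in $2\pi c_1(K_X-\gamma D_\eta)$ and a product Hermitian metric, both invariant under $z\mapsto-z$. The K\"ahler--Einstein equation is \eqref{eqn:main} with $s=s_\eta$, $\mu=1$ and a function $F$ independent of $\eta$. We consider it also for $\eta=0$. By Yau's estimates \cite{Ya}, the solutions are bounded in $C^1$ uniformly for $\abs{\eta}\leq1$, and are smooth off $D_\eta$. By uniqueness they are invariant under $z\mapsto-z$, and they converge uniformly as $\eta\to0$ to the solution for $\eta=0$, which is a product.

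Let $p$ be a point with $z=\xi=0$. Near $p$ the functions $(z,\xi)$ are coordinates. The metric has a potential $u_\eta$, even in $z$, with
\begin{equation*}
	\det u_\eta=\abs{z^2-\eta\xi}^{2\gamma}e^{u_\eta}.
\end{equation*}
These potentials are uniformly Lipschitz and converge uniformly as $\eta\to0$. The limit is a function of $z$ plus a function of $\xi$. Modulo pluriharmonic functions, it equals
\begin{equation}\label{eqn:product}
	A\abs{\xi}^2+B\abs{z}^{2b}/b^2+O(\abs{\xi}^3+\abs{z}^{2b+1}),
\end{equation}
where $A,B>0$ and $\log(AB)$ is its value at $p$.

\subsection{Proof of Theorem \ref{thm:main2}}
Consider maps
\begin{equation*}
	\Phi_k(\zeta,w)=\bigl(t_k\zeta,\ \ell_k(t_k\zeta)+a_kw\bigr),\qquad t_k=\theta^kt_0,
\end{equation*}
such that
\begin{equation}\label{eqn:class}
	\tfrac12\leq a_kt_k^{-b}\sqrt{A/B}\leq2,
\end{equation}
and $\ell_k$ is an even polynomial of degree at most $b$, vanishing at $0$, with coefficients at most $1/2$. Let $c_k$ be the coefficient of $z^2$ in $\ell_k$, and put
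\begin{equation*}
	\lambda_k=t_k^ba_k\abs{1-\eta c_k}^\gamma e^{u_\eta(p)/2},\qquad U_k=\lambda_k^{-1}u_\eta\circ\Phi_k .
\end{equation*}
Then
\begin{equation*}
	\det U_k=\abs{\zeta^2+r_k}^{2\gamma}e^{u_\eta\circ\Phi_k-u_\eta(p)},\qquad \norm{r_k}_{C^1(Q_1)}\leq C\bigl(t_k^2+t_k^{b-2}\bigr).
\end{equation*}
Since $b>2$ and $2\gamma>1$, there is $\kappa\in(0,b-2]$ such that $U_k$ is smooth on $\set{\abs{\zeta}>Ct_k^\kappa}$ and $\bigl\Vert\det U_k-\abs{\zeta}^{2b-2}\bigr\Vert_{C^1}\leq Ct_k^\kappa$. The constants do not depend on $\eta$.

Let $\alpha=\min\set{\alpha_0,\kappa/3}$ and $\epsilon_k=\theta^{k\alpha}\epsilon$, with $\epsilon$ small. Take $\ell_0=0$ and $a_0=\sqrt{B/A}\,t_0^b$. By \eqref{eqn:product}, we can choose $t_0$ so small that $Ct_0^\kappa\leq\epsilon^3$ and that, for $\eta=0$, $U_0$ is $\epsilon/2$-close to $P$. Then we fix $\eta\neq0$ so small that $D=D_\eta$ is smooth and $U_0$ is $\epsilon$-close to $P$.

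Suppose that $U_k$ is $\epsilon_k$-close to $P$. Apply Lemma \ref{lem:improve2} and put
\begin{equation*}
	\ell_{k+1}(z)=\ell_k(z)+a_k\pi(z/t_k),\qquad a_{k+1}=m\theta^ba_k .
\end{equation*}
As $\deg\pi\leq b$, the coefficients of $\ell_k$ change by at most $C\epsilon_k$, and so does $\log(a_kt_k^{-b})$. These changes are summable, so \eqref{eqn:class} and the bound on the coefficients persist if $\epsilon$ is small. The coefficient $c_k$ changes by at most $C\epsilon_kt_k^{b-2}$. Hence
\begin{equation*}
	\lambda_{k+1}/\lambda_k=m\theta^{2b}\bigl(1+O(\epsilon_kt_k^{b-2})\bigr),
\end{equation*}
and $U_{k+1}$ is $\epsilon_{k+1}$-close to $P$ if $t_0$ was chosen small enough.

So the induction continues for all $k$. By (M2), $\lambda_k^{-1}\Phi_k^*g$ converges to $g_b$, locally uniformly off the axis. Finally, in the coordinates $(z^2-\eta\xi,z)$ adapted to $D$, the function $W$ is the squared length of $\partial_z+(2z/\eta)\partial_\xi$. At the point $\Phi_k(1/2,0)$ this vector equals $t_k^{-1}\partial_\zeta+O(t_k/a_k)\partial_w$. Since $\lambda_k$ and $a_k^2$ are both comparable to $t_k^{2b}$, we get
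\begin{equation*}
	W(\Phi_k(1/2,0))\leq C\bigl(t_k^{2b-2}+t_k^2\bigr)\to0 .
\end{equation*}
Thus $W$ is not bounded away from zero near $p$, and the conclusion of Theorem \ref{thm:main1} fails. \qed

\appendix

\section{Proof of Lemma \ref{lem:linear}}

Let $\phi_j=(U_j-P_j)/\epsilon_j$, so that $\abs{\phi_j}\leq1$. By (M2), $\phi_j$ is bounded in $C^{2,1/2}$ on compact sets off the axis. There
\begin{equation*}
	\det U_j=f_j+\epsilon_j\bigl((\phi_j)_{\zeta\bar\zeta}+f_j(\phi_j)_{w\bar w}\bigr)+O(\epsilon_j^2).
\end{equation*}
So a subsequence converges off the axis to a bounded solution $\phi$ of $\phi_{\zeta\bar\zeta}+\abs{\zeta}^{2b-2}\phi_{w\bar w}=0$. The axis has zero capacity, so $\phi$ is harmonic on $X_b$. By (M3) it is continuous. It remains to prove that the convergence is uniform near a point $(0,w_0)$ of the axis.

Given $\kappa>0$, choose $\rho_1>0$ such that $\abs{\phi-\phi(0,w_0)}<\kappa$ on $(0,w_0)+\overline Q_{\rho_1}$. Put $A=2/\rho_1^2$ and choose $\rho<\rho_1$ with $2A\rho^2<\kappa$. On the bidisc $\set{\abs{\zeta}<\rho,\ \abs{w-w_0}<\rho_1}$ consider
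\begin{equation*}
	P_j^\pm=P_j+\epsilon_j\phi(0,w_0)\pm\epsilon_j\bigl(3\kappa+A\abs{w-w_0}^2-2A\psi_j\bigr).
\end{equation*}
For large $j$ these functions are plurisubharmonic, and
\begin{equation*}
	\det P_j^+=(1+\epsilon_jA)(1-2\epsilon_jA)f_j\leq f_j\leq(1-\epsilon_jA)(1+2\epsilon_jA)f_j=\det P_j^- .
\end{equation*}
Since $0\leq\psi_j\leq\abs{\zeta}^2$, we have $P_j^-\leq U_j\leq P_j^+$ on the boundary for large $j$. On $\abs{\zeta}=\rho$ this follows from the convergence off the axis, and on $\abs{w-w_0}=\rho_1$ from $\abs{\phi_j}\leq1$. By (M1), the same inequalities hold inside, up to an error $o(\epsilon_j)$. Hence
\begin{equation*}
	\abs{\phi_j-\phi(0,w_0)}\leq4\kappa+o(1)\qquad\text{on }(0,w_0)+Q_\rho .
\end{equation*}
As $\kappa$ is arbitrary, the lemma follows. \qed

\end{document}
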